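\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Qbar}{\bar{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\hhat}{{\widehat h}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Unlikely Collisions in Moduli Spaces]{Unlikely Collisions in Moduli Spaces of Rational Maps: Bounded Height and Zilber--Pink Theorems}
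\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{collision} between two marked points $a,b$ of a rational map $f$ is a relation $f^n(a)=b$. Let $V$ be an irreducible subvariety of dimension $r$ of the moduli space of rational maps of degree $d\geq 2$ with marked critical points. We consider the collisions and preperiodicity relations which appear on $V$ under specialization. We prove that, outside finitely many atypical subvarieties, the points with $r$ independent such relations have bounded height. We also prove the Zilber--Pink statement for these relations: the subvarieties of $V$ which carry more of them than their codimension lie in finitely many atypical subvarieties, whose number is bounded in terms of the ambient variety and the degree of $V$. Both theorems extend to non-critical marked points and to relations $f^m(a)=f^n(b)$ with $|m-n|$ large. As an application, we solve the collision of orbits problem for independent starting points in any non-Latt\`es family of maximal variation. The proofs rely on recent theorems of Ji and Xie.
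\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We fix integers $d\geq 2$ and $k\geq 1$. All fields contain $\Qbar$, all rational maps are self-maps of $\bP^1$ of degree $d$, and $f^n$ is the $n$-th iterate of $f$. Subvarieties are closed unless we say otherwise. We write $h$ for the absolute logarithmic Weil height and $\hhat_f$ for the canonical height of a map $f$ over $\Qbar$ (see \cite[Chapter~3]{Sil07}). Let $\cM_d=\Rat_d/\PGL_2$ be the moduli space of rational maps, and let
$$\cM_{d,k}=\left(\Rat_d\times(\bP^1)^k\right)/\PGL_2$$
be the moduli space of tuples $(f,a_1,\ldots,a_k)$. The subvariety $\cM_d^{\mathrm{cm}}$ of $\cM_{d,2d-2}$ consists of the tuples in which the $a_i$ are the critical points of $f$, listed with multiplicity.

The model for our results comes from the multiplicative group. For an irreducible subvariety $V$ of $\mathbb G_m^n$, let $V^{\mathrm{oa}}$ be obtained by deleting from $V$ the positive dimensional components of its intersections with cosets whose dimension is larger than expected.

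\begin{theorem}[Bombieri--Masser--Zannier \cite{BMZ07}, Habegger \cite{Hab09}]\label{thm:classical}
Suppose that $V$ is defined over $\Qbar$ and has dimension $r$. Then $V^{\mathrm{oa}}$ is open in $V$, and its points satisfying $r$ independent multiplicative relations have bounded height.
\end{theorem}

The conjectures of Zilber \cite{Zil02} and Pink \cite{Pin05} concern what happens with one relation more. They predict that the subvarieties of $V$ which satisfy more new relations than their codimension are contained in finitely many subvarieties of the same kind.

In a family of rational maps, the role of multiplicative relations is played by relations among the orbits of marked points. The first case to be studied was the one in which every relation says that a marked point is preperiodic. It goes back to Baker and DeMarco \cite{BD11, BD13} and includes the dynamical Andr\'e--Oort conjecture. Ji and Xie \cite{JX26} have just settled this case in all dimensions for non-exceptional maps, and uniform bounds for postcritically finite maps are given in \cite{DMY}.

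Much less is known about relations between two \emph{different} orbits, the simplest of which are the collisions $f^n(a)=b$. For fixed polynomials there are the finiteness theorem of Hsia and Tucker \cite{HT17} and the bounded height and non-density theorems of Ghioca and Nguyen \cite{GN16, GN18}. For varying maps, Ghioca and Shadgar treat two orbits and one target in a one-parameter family of polynomials \cite{GS26a}. In higher dimension, they treat constant starting points and one constant target for the family $z^d+t_1z^{m-1}+\cdots+t_m$ \cite{GS26b}. Here we allow any subvariety of the moduli space and any pattern of collisions.

We need some terminology. A \emph{pair} $(f,a)$ consists of a rational map and a point of $\bP^1$ over an algebraically closed field. Two pairs $(f,a)$ and $(g,b)$ are \emph{related} if both points are preperiodic, or if neither is and the orbit of $(a,b)$ under $f\times g$ is not Zariski dense in $(\bP^1)^2$. This is an equivalence relation (Lemma~\ref{lem:corr}). Pairs are \emph{independent} if none of them is preperiodic and no two are related. When the map is understood, we apply these words to the points. For an irreducible $Y\subseteq\cM_{d,k}$, a property holds \emph{on $Y$} if it holds at the generic point. Let $\delta(Y)$ be the largest number of marked points which are independent on $Y$.

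\begin{definition}\label{def:admissible}
An irreducible locally closed subvariety $X$ of $\cM_{d,k}$ defined over $\Qbar$ is called admissible if the map $X\to\cM_d$ has finite fibers, and if all the marked points are preperiodic at each geometric point of $X$ whose map is a flexible Latt\`es map.
\end{definition}

Every irreducible subvariety of $\cM_d^{\mathrm{cm}}$ over $\Qbar$ is admissible. Moreover, a non-Latt\`es family over $\Qbar$ with generically finite map to $\cM_d$, equipped with arbitrary marked points, gives an admissible variety once its base is shrunk. From now on we fix an admissible $X$ and an embedding of $X$ in a projective space. The degree of a subvariety $V$ is that of its closure, and $h(V)$ is the height of the Chow form of this closure. For irreducible $W\subseteq V\subseteq X$, we call $W$ \emph{atypical} in $V$ if
$$\codim(W,V)<\delta(X)-\delta(W).$$
New relations are counted as follows.

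\begin{definition}\label{def:rank}
Let $Y\subseteq X$ be irreducible. The graph $G(Y)$ has one vertex for each of the $\delta(X)$ classes of non-preperiodic marked points on $X$, and a root vertex containing the points which are preperiodic on $X$. Join the vertices of $a_i$ and $a_j$ if $f^n(a_i)=a_j$ on $Y$ for some $n\geq0$. Join the vertex of $a_i$ to the root if $a_i$ is preperiodic on $Y$. Let $\rho(Y)$ be the number of edges in a spanning forest of $G(Y)$.

For $N\geq1$, let $\tau_N(Y)$ be the number of non-root vertices containing a point $a_i$ which satisfies on $Y$ a relation
\begin{equation}\label{eq:lag}
f^{m+\ell}(a_i)=f^m(a_j)
\end{equation}
with $m\geq 0$, $\ell\geq N$ and $j$ arbitrary ($j=i$ is allowed). Put $\rho_N(Y)=\max\{\rho(Y),\tau_N(Y)\}$.
\end{definition}

Thus $\rho(Y)$ is the number of independent collisions and preperiodicity relations acquired on $Y$. A reader interested only in these may replace $\rho_N$ by $\rho$ in the next two theorems.

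Given a finite collection $\cT$ of irreducible subvarieties of $X$, let $V^{\cT}$ be the union of the \emph{positive dimensional} irreducible components $W$ of the intersections $V\cap Z$, for $Z\in\cT$, such that $\codim(W,V)<\delta(X)-\delta(Z)$. Each such $W$ is atypical in $V$, and B\'ezout's theorem bounds their number and degrees in terms of $\cT$ and $\deg V$. We begin with the counterpart of Habegger's theorem.

\begin{theorem}\label{thm:height}
For every $D\geq1$ there are an integer $N$ and a finite collection $\cT$ of irreducible subvarieties of $X$ over $\Qbar$ with the following property. If $V\subseteq X$ is irreducible, defined over $\Qbar$ and of degree at most $D$, then every $s\in (V\setminus V^{\cT})(\Qbar)$ with $\rho_N(s)\geq\dim V$ satisfies
$$h(s)\leq N\,(1+h(V)).$$
\end{theorem}

Our principal result is the corresponding Zilber--Pink statement, in a uniform form and over $\C$.

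\begin{theorem}\label{thm:ZP}
For every $D\geq1$ there are an integer $N$ and a finite collection $\cT$ of irreducible subvarieties of $X$ over $\Qbar$ with the following property. Let $V$ be an irreducible complex subvariety of $X$ of degree at most $D$. Then, with the exception of at most $N$ points, every irreducible $Y\subseteq V$ such that
$$\rho_N(Y)>\codim(Y,V)$$
is contained in $V^{\cT}$.
\end{theorem}

A complex variety $V$ and its Zariski closure over $\Qbar$ have the same generic relations. Taking this closure as $X$, we obtain:

\begin{cor}\label{cor:critical}
Let $V$ be an irreducible complex subvariety of $\cM_d^{\mathrm{cm}}$ of dimension $r$. The maps in $V$ whose critical points acquire $r+1$ independent collisions or preperiodicity relations are not Zariski dense in $V$.
\end{cor}

For instance, let $V\subset\cM_3^{\mathrm{cm}}$ be a curve on which the four critical points are independent. Then there are only finitely many maps in $V$ for which $c_2$ lies in the orbit of $c_1$ and $c_4$ lies in the orbit of $c_3$. By Theorem~\ref{thm:ZP}, their number is bounded in terms of $\deg V$ alone. Such maps need not have any preperiodic critical point.

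Theorem~\ref{thm:ZP} also gives an exact criterion in the collision of orbits problem of \cite{GS26a, GS26b}, for independent starting points.

\begin{theorem}\label{thm:collision}
Let $f$ be a family of rational maps over an irreducible variety $S$ of positive dimension, with marked points $\alpha_1,\ldots,\alpha_m$ and $\beta_1,\ldots,\beta_m$, all defined over $\Qbar$. Assume that $S\to\cM_d$ is generically finite and that $f$ is not a Latt\`es family. On the generic fiber, assume that the $\alpha_i$ are independent, and that each $\beta_i$ has infinite backward orbit and is not in the forward orbit of $\alpha_i$. Then the set
$$\{s\in S(\C):\ \beta_i(s)\text{ is in the $f_s$-orbit of }\alpha_i(s)\text{ for }1\leq i\leq m\}$$
is Zariski dense in $S$ if and only if $m\leq\dim S$.
\end{theorem}

\begin{remark}\label{rem:scope}
We do not prove the Zilber--Pink statement for all orbit relations. In particular, we do not treat \eqref{eq:lag} when $i\neq j$, the lag $\ell$ is small and $m$ is large. See Section~\ref{sec:general}.
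\end{remark}

The deep ingredients of the proofs are the non-degeneracy criterion and the relative Bogomolov theorem from the preprint of Ji and Xie \cite{JX26}, together with the height inequality of Yuan and Zhang \cite{YZ}. We use them as stated in Theorem~\ref{thm:input}, and deduce a Schanuel-type inequality for points whose canonical height is negligible compared with the height of the map (Proposition~\ref{prop:schanuel}).

To produce such points, we show that in each connected component of the graph of collisions one class dominates all the others in height (Proposition~\ref{prop:dominate}). Playing this kind of domination against the height bound coming from an algebraic dependence is the technique used by Ghioca and Nguyen \cite{GN16} for fixed maps. The fact that a long collision forces a small height is also central in \cite{HT17, GS26b}. Uniformity in $V$ comes from minimizing a predimension (Proposition~\ref{prop:strong}), a device from Hrushovski's constructions in model theory which Zilber \cite{Zil02} applied to tori.

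In Section~\ref{sec:relations} we study how dynamical relations specialize and descend. Section~\ref{sec:height} collects the facts about heights, and Section~\ref{sec:small} contains the three propositions just mentioned. Theorems~\ref{thm:height} and~\ref{thm:ZP} are proved in Sections~\ref{sec:proof height} and~\ref{sec:proof ZP}. In the last section we prove Theorem~\ref{thm:collision} and discuss the remaining relations.

\section{Structure of dynamical relations}\label{sec:relations}

In this section, $f$ and $g$ are rational maps over an algebraically closed field $K$. An \emph{invariant correspondence} is a closed set $\Gamma\subset(\bP^1)^2$ which contains no horizontal or vertical line and satisfies $(f\times g)(\Gamma)\subseteq\Gamma$. Both of its projections are finite.

\begin{lemma}\label{lem:corr}
The pairs $(f,a)$ and $(g,b)$ are related if and only if $(a,b)$ lies on an invariant correspondence. Being related is an equivalence relation, and $(f,a)$ is related to $(f,f^n(a))$ for every $n\geq0$.
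\end{lemma}

\begin{proof}
If the pairs are related, take the closure of the orbit of $(a,b)$. It is finite when both points are preperiodic. Otherwise a horizontal or vertical line meets the orbit at most once, so it is not a component of the closure. Conversely, suppose that the orbit lies on an invariant correspondence. Then it is not dense, and one of its projections is finite if and only if the other is. The last assertions hold because transposes and composites of invariant correspondences are invariant correspondences, and the graph of $f^n$ is one for $f\times f$.
\end{proof}

\begin{lemma}\label{lem:specialize}
Let $Y\subseteq\cM_{d,k}$ be irreducible. Two marked points which are related on $Y$ are related at every geometric point of $Y$. In particular, $\delta$ does not increase on passing to a subvariety.
\end{lemma}

\begin{proof}
The preimage of $Y$ in $\Rat_d\times(\bP^1)^k$ is irreducible, and each of its local rings is dominated by a valuation ring. So we may assume that $K$ is a valued field of residue characteristic $0$ and that $f$ has good reduction $\bar f$. By Lemma~\ref{lem:corr}, it suffices to show that the reduction $\bar\Gamma$ of an invariant correspondence $\Gamma$ for $f\times f$ is one for $\bar f\times\bar f$.

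Let $P(x,y)$ be an equation for the one-dimensional part of $\Gamma$, scaled so that its reduction $\bar P$ is defined and nonzero. Then $\bar\Gamma$ is the union of $\{\bar P=0\}$ and a finite set, and it is invariant. By symmetry, we only have to show that the finite set
$$E:=\{z:\ \bP^1\times\{z\}\subseteq\bar\Gamma\}$$
is empty. Assume that it is not, and note that $\bar f(E)\subseteq E$.

The fixed points of $f^n$ reduce, with multiplicities, to those of $\bar f^n$. Hence $f$ has infinitely many periodic points $x$ with $\bar P(\bar x,\cdot)\neq0$. For such an $x$, of period $n$, the set of $y$ with $(x,y)\in\Gamma$ and $\bar y\in E$ is finite, non-empty and mapped to itself by $f^n$. So it contains a periodic point. Since the second projection of $\Gamma$ is finite, infinitely many periodic points of $f$ reduce to a single point $z\in E$.

Thus the multiplicity of $z$ as a fixed point of $\bar f^n$ is unbounded in $n$. This is impossible in characteristic $0$. Indeed, the multiplicity exceeds $1$ only if $\bar f^n$ is tangent to the identity at $z$. If the first iterate with this property is $t+ct^e+\cdots$ in a local coordinate, with $c\neq0$, then the others are $t+qct^e+\cdots$ with $q\geq1$.
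\end{proof}

A map is \emph{exceptional} if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map. An exceptional map whose class $[f]\in\cM_d$ is not a $\Qbar$-point is a flexible Latt\`es map (see \cite[Chapter~6]{Sil07}). We call a pair non-exceptional if its map is. We identify a pair with its class $p=[f,a]\in\cM_{d,1}(K)$, and write $\Qbar(p)\subseteq K$ for the field generated by the coordinates of this class.

\begin{lemma}\label{lem:rigid}
Let $p=[f,a]$ and $q=[g,b]$ be related and not preperiodic, and suppose that $f$ is not exceptional. Then $[f]$ is algebraic over $\Qbar([g])$, and $p$ is algebraic over $\Qbar(q)$.
\end{lemma}

\begin{proof}
The closure of the orbit of $(a,b)$ contains an irreducible curve $C$ which dominates both factors, contains a point $(f^m(a),g^m(b))$, and is fixed by some $(f\times g)^\ell$. Let $\psi$ be the induced self-map of the normalization of $C$.

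Let $z$ be a periodic point of $f$. An iterate of $\psi$ maps the finite fiber over $z$ to itself, so some $\psi^n$ has a fixed point $w$ in this fiber. Let $\lambda$ be its multiplier, and let $e_1,e_2$ be the local degrees of the two projections at $w$. Comparing leading terms, we see that $f^{\ell n}$ has multiplier $\lambda^{e_1}$ at $z$, and that $g^{\ell n}$ has a fixed point with multiplier $\lambda^{e_2}$. So all multipliers of $f$ are algebraic over $\Qbar([g])$. By McMullen's theorem \cite[Corollary~2.3]{McM87}, finitely many symmetric functions of the multipliers define a morphism on $\cM_d$ which has finite fibers away from the flexible Latt\`es maps. This gives the first assertion.

Let $F$ be the algebraic closure of $\Qbar(q)$ in $K$. After conjugating, we may now assume that $f$, $g$ and $b$ are defined over $F$. We have just seen that $C$ contains infinitely many periodic points of $f\times g$. They are $F$-points, so $C$ is defined over $F$. Hence $f^m(a)$ is an $F$-point, and so is $a$.
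\end{proof}

\begin{example}
Theorem~\ref{thm:height} fails without the finiteness of the fibers of $X\to\cM_d$. As in \cite{GN16}, fix $f$ and a non-preperiodic point $a_1$, and let $a_2$ vary freely. The collision points $a_2=f^n(a_1)$ of this curve have unbounded height.
\end{example}

\section{Properties of the height}\label{sec:height}

We first state the results that we take from \cite{JX26} and \cite{YZ}.

\begin{theorem}[Ji--Xie, Yuan--Zhang]\label{thm:input}
Let $S$ be a smooth irreducible variety of dimension $t\geq1$ over $\Qbar$, embedded as a locally closed subset of a projective space. Let $(f_1,a_1),\ldots,(f_m,a_m)$ be families of pairs over $S$ whose generic fibers are non-exceptional and independent. For $s\in S(\Qbar)$ put $\hhat(s)=\sum_i\hhat_{f_{i,s}}(a_i(s))$.
\begin{itemize}
\item[(a)] Suppose that $m=t$ and that, for each $J\subseteq\{1,\ldots,m\}$, the image of $S$ in $\prod_{i\in J}\cM_{d,1}$ has dimension at least $|J|$. Then there is a constant $C$ such that $h(s)\leq C(1+\hhat(s))$ on a dense open subset of $S$.
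\item[(b)] If $\{s:\hhat(s)<\epsilon\}$ is Zariski dense in $S$ for every $\epsilon>0$, then $m\leq t$.
\end{itemize}
\end{theorem}

\begin{proof}
We explain how this is read off from the references. Let $\Phi=f_1\times\cdots\times f_m$, let $\Sigma\subset S\times(\bP^1)^m$ be the graph of $(a_1,\ldots,a_m)$, and let $T_i$ be the bifurcation current of $(f_i,a_i)$.

In (a), each $T_i$ is nonzero. If $f_i$ is not isotrivial, this is DeMarco's theorem \cite[Theorem~1.1]{DeM16}: a marked point of a non-isotrivial algebraic family is preperiodic if its iterates form a normal family. If $f_i$ is isotrivial, then on a cover of $S$ the current $T_i$ is the pull-back of the equilibrium measure by a non-constant map. By \cite[Theorem~1.3]{JX26}, the non-vanishing of each $T_i$, pairwise independence and our dimension hypothesis together imply $T_1\wedge\cdots\wedge T_t\neq0$. This means that $\Sigma$ is non-degenerate in the sense of \cite[\S6.2]{YZ}, and (a) is then the height inequality \cite[Theorem~6.2.2]{YZ}.

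In (b), \cite[Theorem~1.4]{JX26} says that the least relative dimension of a $\Phi$-preperiodic subvariety containing $\Sigma$ equals the largest $\ell$ with $(T_1+\cdots+T_m)^\ell\neq0$. So it is at most $t$. On the other hand, a proper irreducible periodic subvariety for a product of non-exceptional maps has a non-dominant projection to some one or two of the factors (\cite[Proposition~2.21]{MS14} and \cite{Med07}; see also \cite{GNY18}). By independence, the orbit of $(a_1,\ldots,a_m)$ is therefore dense in the generic fiber, and the least relative dimension above is $m$.
\end{proof}

It is convenient to treat a sequence of algebraic points as a single point over a larger field. Fix a non-principal ultrafilter on the positive integers. The phrase ``for almost all $n$'' refers to this ultrafilter. Let $\K$ be the corresponding ultrapower of $\Qbar$, that is, the field of sequences $(x_n)$ modulo equality for almost all $n$. It is algebraically closed and contains $\Qbar$.

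A subvariety $W$ of $X$ over $\K$ is represented by a sequence $(W_n)$ of subvarieties over $\Qbar$ of bounded degree, and every such sequence defines one. By \L o\'s's theorem, assertions about irreducibility, dimension and inclusion hold for $W$ if and only if they hold for almost all $W_n$. If $F\subseteq\K$ is algebraically closed, the \emph{locus over $F$} of a $\K$-point $s$ is the smallest subvariety defined over $F$ which contains $s$. It is irreducible of dimension $\trdeg_FF(s)$.

Heights of $\K$-points are sequences of non-negative real numbers. We write $u=O(v)$ if, for some $C$, we have $u_n\leq Cv_n$ for almost all $n$. We write $u=o(v)$ if this holds for every $C>0$. Fix an embedding of $\cM_d$ in an affine space. For a pair $p=[f,a]$ over $\K$, put
$$H(f):=\big(1+h([f_n])\big)_n\qquad\text{and}\qquad\hhat(p):=\big(\hhat_{f_n}(a_n)\big)_n.$$

\begin{lemma}\label{lem:easy}
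Let $x$ and $y$ be finite tuples from $\K$, and let $p=[f,a]$ and $q=[g,b]$ be pairs over $\K$.
\begin{itemize}
\item[(a)] If $y$ is algebraic over $\Qbar(x)$, then $h(y)=O(1+h(x))$.
\item[(b)] If $p$ is algebraic over $\Qbar([f])$, then $\hhat(p)=O(H(f))$.
\item[(c)] If $p$ and $q$ are related, then $\hhat(p)=O(\hhat(q))$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Each coordinate of $y$ is a root of a polynomial with coefficients in $\Qbar[x]$ whose leading coefficient is nonzero, hence nonzero at $x_n$ for almost all $n$. The height of a root is bounded by the height of the polynomial plus a constant depending on the degree (compare \cite[\S3]{GN16}).

(b) Choose a representative $(f,a)$ which is algebraic over $\Qbar([f])$. We have $\hhat_{f_n}(a_n)\leq h(a_n)+C_d(1+h(f_n))$, where $h(f_n)$ is the height of the coefficients. Now apply (a).

(c) Let $\Gamma$ be an invariant correspondence through $(a,b)$. For almost all $n$, the set $\Gamma_n$ is an invariant correspondence through $(a_n,b_n)$, of degree bounded independently of $n$. On $\Gamma_n$ we have $h(u)\leq Ch(v)+C_n$, where $C$ depends only on this degree. Apply this to $(f_n^m(a_n),g_n^m(b_n))$, divide by $d^m$ and let $m\to\infty$.
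\end{proof}

\begin{cor}\label{cor:input}
Let $p_i=[f_i,a_i]$, for $1\leq i\leq m$, be independent non-exceptional pairs over $\K$, and suppose that $t:=\trdeg_{\Qbar}\Qbar(p_1,\ldots,p_m)\geq1$.
\begin{itemize}
\item[(a)] If $m=t$ and every $j$ of the pairs generate a field of transcendence degree at least $j$, then $H(f_i)=O\big(1+\sum_j\hhat(p_j)\big)$ for each $i$.
\item[(b)] If $\hhat(p_i)=o(1)$ for each $i$, then $m\leq t$.
\end{itemize}
\end{cor}

\begin{proof}
Choose representatives which are algebraic over $\Qbar(p_1,\ldots,p_m)$. They form a $\K$-point $s$ of $(\Rat_d\times\bP^1)^m$. Let $S$ be the smooth part of its locus over $\Qbar$, so that $\dim S=t$. The generic fibers of the tautological families over $S$ are the given pairs, and each dense open subset of $S$ contains $s_n$ for almost all $n$. Both parts now follow from Theorem~\ref{thm:input}, since $H(f_i)=O(1+h(s))$.
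\end{proof}

\section{Basic properties of small pairs}\label{sec:small}

\begin{definition}
A pair $p=[f,a]$ over $\K$ is called small if $\hhat(p)=o(H(f))$.
\end{definition}

By Lemma~\ref{lem:easy}(c), if two points are related under the same map and one is small, then so is the other. Note that the words ``preperiodic'' and ``related'' keep their usual meaning over the field $\K$. For example, if $a_n$ has exact period $n$, then $[f,a]$ is small but not preperiodic.

\begin{proposition}\label{prop:schanuel}
If $p_1,\ldots,p_m$ are independent, small and non-exceptional, then
$$\trdeg_{\Qbar}\Qbar(p_1,\ldots,p_m)\geq m.$$
\end{proposition}

\begin{proof}
Take a counterexample with $m$ minimal, and write $p_i=[f_i,a_i]$. If $m=1$, then $p_1$ is a $\Qbar$-point. Being small, it has canonical height $0$, so it is preperiodic. This is excluded.

So $m\geq2$. By minimality, any $j<m$ of the pairs generate a field of transcendence degree at least $j$, and all of them generate one of transcendence degree exactly $m-1$. Hence Corollary~\ref{cor:input}(a) applies to every set $J$ of $m-1$ indices, and gives
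$$\sum_{i\in J}H(f_i)=O\Big(1+\sum_{i\in J}\hhat(p_i)\Big)=O(1)+o\Big(\sum_{i\in J}H(f_i)\Big).$$
Therefore $H(f_i)=O(1)$ and $\hhat(p_i)=o(1)$ for all $i$. This contradicts Corollary~\ref{cor:input}(b).
\end{proof}

The same inequality holds over a suitable field containing any given parameters.

\begin{proposition}\label{prop:strong}
Every subfield $F_0\subset\K$ which is finitely generated over $\Qbar$ is contained in a countable algebraically closed field $F\subset\K$ with the following property. If $p_1,\ldots,p_m$ are independent, small and non-exceptional, and none of them is an $F$-point of $\cM_{d,1}$, then
$$\trdeg_FF(p_1,\ldots,p_m)\geq m.$$
\end{proposition}

\begin{proof}
For a finite set $A$ of independent small non-exceptional pairs, put
$$\partial(A):=\trdeg_{\Qbar}F_0(A)-|A|.$$
This is a non-negative integer by Proposition~\ref{prop:schanuel}. Choose $A$ with $\partial(A)$ minimal, and let $F$ be the algebraic closure of $F_0(A)$ in $\K$. Let $p_1,\ldots,p_m$ be as in the statement. By Lemma~\ref{lem:rigid}, no $p_i$ is related to a member of $A$. So $A'=A\cup\{p_1,\ldots,p_m\}$ is again independent, and
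\[0\leq\partial(A')-\partial(A)=\trdeg_FF(p_1,\ldots,p_m)-m.\qedhere\]
\end{proof}

We now return to the admissible variety $X$. If $s\in X(\K)$ is represented by $(f,a_1,\ldots,a_k)$, we call the $[f,a_i]$ the \emph{marked pairs} of $s$. Since $X\to\cM_d$ has finite fibers, $s$ is algebraic over $\Qbar([f])$. Lemma~\ref{lem:easy} gives
\begin{equation}\label{eq:upper}
h(s)=O(H(f))\qquad\text{and}\qquad\hhat([f,a_i])=O(H(f))\quad\text{for }1\leq i\leq k.
\end{equation}

\begin{proposition}\label{prop:dominate}
Let $s=(s_n)\in X(\K)$, and let $Z$ be its locus over $\Qbar$. If $\rho_n(s_n)\geq q$ for almost all $n$, then $s$ has at least $q-\delta(X)+\delta(Z)$ independent small marked pairs.
\end{proposition}

\begin{proof}
The non-preperiodic marked points of $s$ form $\delta(Z)$ classes. We must show that at most $\delta(X)-q$ of these classes fail to be small. By Lemma~\ref{lem:specialize}, each class is a union of non-root vertices. One of the following two cases occurs for almost all $n$.

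\emph{Case 1: $\tau_n(s_n)\geq q$.} There are $q$ marked points, lying in distinct non-root vertices, each of which satisfies at $s_n$ a relation \eqref{eq:lag} with $\ell\geq n$, for almost all $n$. For such a point $a_i$ we have
$$\hhat_{f_n}(a_{i,n})\leq d^{-n}\max_j\hhat_{f_n}(a_{j,n}),$$
so it is small by \eqref{eq:upper}. Only $\delta(X)-q$ non-root vertices remain.

\emph{Case 2: $\rho(s_n)\geq q$.} The graph $G(s_n)$ is one and the same graph $G$ for almost all $n$. It has at most $\delta(X)-q$ connected components other than that of the root. By Lemmas~\ref{lem:corr} and~\ref{lem:specialize}, the points in the component of the root are preperiodic at $s_n$ for almost all $n$, so they are small. It remains to show that, in any other component, the points which are not small are all related.

For $x\in\bP^1(\K)$ and a sequence $\nu=(\nu_n)$ of non-negative integers, put $f^\nu(x):=(f_n^{\nu_n}(x_n))_n\in\bP^1(\K)$. If $(x,y)$ lies on an invariant correspondence $\Gamma$, then so does $(f^\nu(x),f^\nu(y))$, because $\Gamma_n$ is invariant for almost all $n$. Thus $f^\nu$ sends related points to related points. Write $x\preceq y$ if $f^\nu(x)$ is related to $y$ for some $\nu$. This relation is reflexive and has three further properties.
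\begin{itemize}
\item[(i)] It is transitive. If $\nu$ and $\nu'$ witness $x\preceq y$ and $y\preceq z$, then $\nu+\nu'$ witnesses $x\preceq z$.
\item[(ii)] If $x\preceq y$ and $x\preceq z$, then $y$ and $z$ are comparable. Indeed, let $\nu$ and $\nu'$ be witnesses, say with $\nu_n\leq\nu'_n$ for almost all $n$. Then $f^{\nu'-\nu}(y)$ is related to $f^{\nu'}(x)$, hence to $z$.
\item[(iii)] If $a_i\preceq a_j$, then either $a_i$ is related to $a_j$, or $a_i$ is small. Indeed, a witness $\nu$ is either constant for almost all $n$, which gives the first alternative, or satisfies $d^{-\nu}=o(1)$. In the latter case Lemma~\ref{lem:easy}(c) and \eqref{eq:upper} give
$$\hhat([f,a_i])=d^{-\nu}\,\hhat([f,f^\nu(a_i)])=o(H(f)).$$
\end{itemize}

Points in the same vertex are comparable, and so are points which collide at $s_n$ for almost all $n$. Hence the points of a component not containing the root can be listed so that each one after the first is comparable to an earlier one. We claim that every initial segment of this list contains an upper bound for itself. Suppose that $y$ is such a bound, and that the next point $z$ is comparable to the earlier point $x$. If $z\preceq x$, then $z\preceq y$ by (i). If $x\preceq z$, then $y$ and $z$ are comparable by (ii), and the larger one is a bound for the longer segment. This proves the claim.

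So the component contains a point $a_j$ with $a_i\preceq a_j$ for all of its points $a_i$. By (iii), those $a_i$ which are not small are related to $a_j$.
\end{proof}

We shall supplement the marked pairs by auxiliary ones. Fix a non-exceptional map $g$ over $\Qbar$, for instance $g(z)=z^d+1$. Since $g$ has only finitely many automorphisms, $\Qbar(x)$ is a finite extension of $\Qbar([g,x])$ for each $x\in\K$.

\begin{lemma}\label{lem:auxiliary}
Let $s\in X(\K)\setminus X(\Qbar)$, and let $p_1,\ldots,p_u$ be independent marked pairs of $s$. Let $x_1,\ldots,x_e\in\K$ be algebraically independent over $\Qbar$. Then $p_1,\ldots,p_u,[g,x_1],\ldots,[g,x_e]$ are non-exceptional and independent.
\end{lemma}

\begin{proof}
Let $f$ be the map of $s$. Its class $[f]$ is not a $\Qbar$-point. If $f$ is exceptional, it is therefore a flexible Latt\`es map, and $u=0$ by admissibility. So all the listed pairs are non-exceptional. The $x_j$ are transcendental, hence not preperiodic for $g$. By Lemma~\ref{lem:rigid}, a relation between $[g,x_i]$ and $[g,x_j]$ would make $x_i$ algebraic over $\Qbar(x_j)$, while a relation between $p_i$ and $[g,x_j]$ would make $[f]$ a $\Qbar$-point.
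\end{proof}

\section{Proof of Theorem~\ref{thm:height}}\label{sec:proof height}

Enumerate the irreducible subvarieties of $X$ over $\Qbar$, and let $\cT_n$ consist of the first $n$ of them. Suppose that the theorem is false for some $D$. Then for each $n$ there are an irreducible $V_n$ over $\Qbar$ of degree at most $D$ and an algebraic point $s_n\in V_n\setminus V_n^{\cT_n}$ such that
\begin{equation}\label{eq:large}
\rho_n(s_n)\geq\dim V_n\qquad\text{and}\qquad h(s_n)>n\,(1+h(V_n)).
\end{equation}
These define an irreducible subvariety $V$ over $\K$, of dimension $r$ say, and a point $s\in V(\K)$ with map $f$. We write $h(V)$ for the sequence $(h(V_n))$.

Scale the Chow form of $V$ so that one coefficient is $1$, and let $F\subset\K$ be the algebraic closure of the field generated by its coefficients. Then $V$ is defined over $F$. Choose a transcendence basis $x_1,\ldots,x_e$ of $F$ over $\Qbar$ among these coefficients, so that $h(x_j)\leq h(V)$.

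Let $W$ and $Z$ be the loci of $s$ over $F$ and over $\Qbar$, and put $w=\dim W$. If $w=0$, then Lemma~\ref{lem:easy}(a) gives $h(s)=O(1+h(V))$, contrary to \eqref{eq:large}. So $w\geq1$. For almost all $n$ we have $Z\in\cT_n$ and $s_n\in W_n\subseteq V_n\cap Z$. Hence $s_n$ lies on a component of $V_n\cap Z$ of dimension at least $w$. Since $s_n\notin V_n^{\cT_n}$, this forces
$$r-w\geq\delta(X)-\delta(Z).$$
By Proposition~\ref{prop:dominate} with $q=r$, the point $s$ has $w$ independent small marked pairs $p_1,\ldots,p_w$.

Consider the $w+e$ pairs $p_1,\ldots,p_w,[g,x_1],\ldots,[g,x_e]$. They are non-exceptional and independent by Lemma~\ref{lem:auxiliary}. The point $s$ is algebraic over $\Qbar([f])$, hence over each $\Qbar(p_i)$. Therefore the $w+e$ pairs generate a field of transcendence degree $\trdeg_{\Qbar}F(s)=w+e$. Any $j$ of the auxiliary pairs generate a field of transcendence degree $j$, and adjoining one or more of the $p_i$ raises this by at least $\trdeg_FF(s)=w$. Thus Corollary~\ref{cor:input}(a) applies:
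$$H(f)=O\Big(1+\sum_{i=1}^w\hhat(p_i)+\sum_{j=1}^e\hhat([g,x_j])\Big)=o(H(f))+O(1+h(V)).$$
So $H(f)=O(1+h(V))$. By \eqref{eq:upper} we get $h(s)=O(1+h(V))$, which contradicts \eqref{eq:large}. \qed

\section{Proof of Theorem~\ref{thm:ZP}}\label{sec:proof ZP}

Let $\cT_n$ be as in the previous section, and suppose that the theorem is false for some $D$. Call an irreducible $Y\subseteq V$ \emph{$n$-bad} if $\rho_n(Y)>\codim(Y,V)$ and $Y\not\subseteq V^{\cT_n}$. Then for each $n$ there is an irreducible complex subvariety $V_n$ of degree at most $D$ which has either an $n$-bad subvariety $Y_n$ of positive dimension, or $n+1$ distinct $n$-bad points.

We may assume that these data are defined over $\Qbar$. Indeed, for fixed $n$, the lower bounds on $\rho_n$ are ensured by finitely many orbit relations, which are closed conditions defined over $\Qbar$. Once these relations and the degrees are fixed, the existence of the data is a first-order statement about algebraically closed fields with parameters in $\Qbar$. It holds in $\C$, so it holds in $\Qbar$.

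For almost all $n$ the same alternative occurs, $V_n$ has the same dimension $r$, and the bad subvarieties have the same dimension $e$. Let $V=(V_n)$. It is defined over a finitely generated field $F_0\subset\K$. Let $F\supseteq F_0$ be the countable field given by Proposition~\ref{prop:strong}.

\begin{lemma}\label{lem:choice}
There are a point $s=(s_n)\in X(\K)\setminus X(F)$, elements $x_1,\ldots,x_e\in\Qbar(s)$ and, for almost all $n$, an $n$-bad subvariety $Y_n\ni s_n$ of $V_n$ of dimension $e$, such that:
\begin{itemize}
\item[(a)] if $W$ is the locus of $s$ over $F$, then $Y_n\subseteq W_n$ for almost all $n$;
\item[(b)] the $x_j$ are algebraically independent over $F$, and the pairs $[g,x_j]$ are small.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $e=0$. List $X(F)$ as $y^1,y^2,\ldots$, and fix sequences $(y^j_n)_n$ representing these points. Let $s_n$ be an $n$-bad point of $V_n$ different from $y^1_n,\ldots,y^n_n$, and put $Y_n=\{s_n\}$. Then $s\notin X(F)$, part (a) is clear and part (b) is empty.

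Now let $e>0$. We can find $e$ ratios $\xi_1,\ldots,\xi_e$ of homogeneous coordinates, with a common denominator, which restrict to algebraically independent rational functions on $Y_n$. There are finitely many possible choices, so one choice works for almost all $n$. List the subvarieties of $X$ defined over $F$ as $E^1,E^2,\ldots$, and fix representing sequences $(E^j_n)_n$.

Remove from $Y_n$ the zeros of the common denominator, and those $E^j_n$ with $j\leq n$ which do not contain $Y_n$. The remaining open set dominates $\mathbb A^e$ under $(\xi_1,\ldots,\xi_e)$. Tuples of $g$-preperiodic points are Zariski dense in $\mathbb A^e$. So this open set contains an algebraic point $s_n$ for which every $\xi_j(s_n)$ is $g$-preperiodic. Put $x_j=\xi_j(s)$. Then $\hhat([g,x_j])=0$, so these pairs are small.

By construction, if $s\in E^j$, then $Y_n\subseteq E^j_n$ for almost all $n$. This gives (a). It also shows that a nonzero polynomial relation over $F$ among the $x_j$ would give a nonzero polynomial relation among the $\xi_j$ on $Y_n$ for almost all $n$, which is impossible. This gives (b), and in particular $s\notin X(F)$.
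\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:ZP}]
Let $s$, $W$ and $x_1,\ldots,x_e$ be as in the lemma. Let $Z$ be the locus of $s$ over $\Qbar$, and put $w=\dim W\geq1$. Orbit relations which hold on $Y_n$ hold at $s_n$, so for almost all $n$
$$\rho_n(s_n)\geq\rho_n(Y_n)\geq r-e+1.$$
Let $p_1,\ldots,p_u$ be a largest set of independent small marked pairs of $s$. Proposition~\ref{prop:dominate} gives
\begin{equation}\label{eq:many}
u\geq r-e+1-\delta(X)+\delta(Z).
\end{equation}

The pairs $p_1,\ldots,p_u,[g,x_1],\ldots,[g,x_e]$ are small, and they are non-exceptional and independent by Lemma~\ref{lem:auxiliary}. None of them is an $F$-point: each $x_j$ is transcendental over $F$, and $s\notin X(F)$ is algebraic over each $\Qbar(p_i)$. All of them are defined over $F(s)$. By the choice of $F$,
\begin{equation}\label{eq:few}
u+e\leq\trdeg_FF(s)=w.
\end{equation}
Combining \eqref{eq:many} and \eqref{eq:few}, we obtain
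$$r-w<\delta(X)-\delta(Z).$$

Since $V$ is defined over $F$, we have $W\subseteq V\cap Z$. So for almost all $n$ we have $Z\in\cT_n$ and $Y_n\subseteq W_n\subseteq V_n\cap Z$, with $W_n$ irreducible of dimension $w\geq1$. A component of $V_n\cap Z$ containing $W_n$ is then part of $V_n^{\cT_n}$. Hence $Y_n\subseteq V_n^{\cT_n}$, contradicting the fact that $Y_n$ is $n$-bad.
\end{proof}

\section{Prescribed targets and more general relations}\label{sec:general}

\subsection{Proof of Theorem~\ref{thm:collision}}

Replace $S$ by a dense open subset $X$ of the closure of its image in $\cM_{d,2m}$. This changes neither the dimension nor the density of the set in question. We choose $X$ so small that it has finite fibers over $\cM_d$ and contains no flexible Latt\`es map; then $X$ is admissible. We may also assume that every $\beta_i$ has infinite backward orbit at every point of $X$, since this is the open condition $f^{-2}(\beta_i)\neq\{\beta_i\}$.

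Theorem~\ref{thm:ZP} with $V=X$ gives an integer $N$ and a proper closed subset $E\subset X$ such that
\begin{equation}\label{eq:typical}
\tau_N(Y)\leq\codim(Y,X)\quad\text{for every irreducible }Y\not\subseteq E.
\end{equation}
Enlarge $E$ by the loci $f^n(\alpha_i)=\beta_i$ with $n<N$, which are proper closed subsets by hypothesis. The $\alpha_i$ lie in distinct non-root vertices. So for $Y\not\subseteq E$, each $\alpha_i$ which collides with $\beta_i$ on $Y$, or is preperiodic on $Y$, contributes one to $\tau_N(Y)$.

If $m>\dim X$, then \eqref{eq:typical} shows that every point at which all $m$ collisions occur lies in $E$.

Now let $m\leq\dim X$, and let $E'\supseteq E$ be any proper closed subset of $X$. For $0\leq j\leq m$ we construct an irreducible $Y_j\not\subseteq E'$ of codimension $j$ on which the first $j$ collisions hold. The existence of $Y_m$ proves density. Put $Y_0=X$, and suppose that $Y_j$ is given for some $j<m$. Then $\dim Y_j\geq1$, and $\alpha_{j+1}$ is not preperiodic on $Y_j$ by \eqref{eq:typical}.

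Choose a smooth irreducible variety $Y'$ with a dominant quasi-finite map to $Y_j\setminus E'$, such that $Y'$ carries a corresponding family together with three disjoint sections which are iterated preimages of $\beta_{j+1}$. This family is not isotrivial. By \cite[Theorem~1.1]{DeM16}, the iterates of $\alpha_{j+1}$ do not form a normal family on $Y'$. By Montel's theorem, one of them meets one of the three sections. So for some $n$ the locus $f^n(\alpha_{j+1})=\beta_{j+1}$ in $Y'$ is non-empty. It is locally given by one equation, so it contains an irreducible hypersurface. Let $Y_{j+1}$ be the closure of the image of this hypersurface in $X$. \qed

\subsection{Relations with bounded lag}

Adding finitely many iterates of the $a_j$ to the list of marked points preserves admissibility. Hence Theorems~\ref{thm:height} and~\ref{thm:ZP} remain true if, for a fixed $L$, we count as a collision every relation $f^n(a_i)=f^m(a_j)$ with $m\leq L$. Relations with large $|m-n|$ are counted by $\tau_N$. Our method does not reach the remaining ones.

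\begin{question}
Do Theorems~\ref{thm:height} and~\ref{thm:ZP} hold with $\rho_N(Y)$ replaced by $\delta(X)-\delta(Y)$?
\end{question}

The basic obstacle is the relation $f^m(a_1)=f^m(a_2)$ with $m$ large. It makes the two canonical heights equal, so neither point need be small. Already for one such relation on a curve, boundedness of the height is the subject of a conjecture of DeMarco, Ghioca, Krieger, Nguyen, Tucker and Ye \cite{DGKNTY}.

\end{document}
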